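\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\bd}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\pf}[1][Proof]{\noindent{\bf #1}\quad}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title{Cosmetic Surgery and the Homotopy Class of a Knot}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that in every closed orientable hyperbolic 3--manifold, all the knots
in almost every free homotopy class are determined by their complements, even
if orientation reversing homeomorphisms are allowed. Of the roughly $e^{2L}/2L$
classes of length at most $L$, no more than $L^Ce^L$ contain a knot with a
non-trivial Dehn surgery preserving the fundamental group. An analogous
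statement for random classes holds in every closed orientable 3--manifold whose
fundamental group is not virtually solvable.
\end{abstract}

\section{Introduction}

Our subject is Dehn surgery, and the question of when a non-trivial surgery can
give back the manifold in which it was performed.

Let $K$ be a knot in a closed oriented 3--manifold $Y$, with exterior $X$ and
meridian $\mu$. For a slope $r$ on $\bd X$, write $X(r)$ for the Dehn filling
along $r$, so that $X(\mu)=Y$. A surgery along $r\ne\mu$ is {\it cosmetic} if
$X(r)$ is again homeomorphic to $Y$. Following Bleiler, Hodgson and Weeks
\cite{BHW}, it is {\it truly} or {\it reflectively} cosmetic according as the
homeomorphism preserves or reverses orientation. A knot without cosmetic
surgeries is determined by its complement.

Four conjectures close the paper \cite{BHW}. The first two are forms of Gordon's
cosmetic surgery conjecture \cite{Go}: apart from the examples supplied by a
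solid torus, truly cosmetic surgeries do not exist, and knots are determined by
their oriented complements. The other two assert that orientation is irrelevant
for hyperbolic knots, and in particular for closed geodesics, in a hyperbolic
manifold. That paper also asks what happens when homeomorphism is weakened to
homotopy equivalence. The unoriented conjectures have turned out to admit
exceptions. Ichihara, Jong and Masai \cite{IJ} found an exotic reflective example
with hyperbolic fillings, and Ren \cite{Ren} has constructed infinite families.

Much is known if one fixes the exterior. A hyperbolic $X$ has only finitely many
pairs of inequivalent slopes with homeomorphic fillings \cite{BHW}, and Futer,
Purcell and Schleimer \cite{FPS} made this effective. For knot exteriors in
$S^3$, the oriented conjecture was reduced to a single pair of slopes by Ni and
Wu \cite{NW}, Hanselman \cite{Ha}, and Daemi, Lidman and Miller Eismeier
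\cite{DLM}, and a proof has recently been given in \cite{OAI}.

It is harder to fix $Y$ and let the knot vary. The oriented conjecture holds in
$S^3$ by Gordon and Luecke \cite{GL}, in $S^2\times S^1$ by Gabai \cite{Ga}, and
in manifolds with finite fundamental group by Lee \cite{Lee}. In other manifolds
one has results for special homotopy or homology classes. Null-homotopic knots
are determined by their oriented complements; see Lackenby \cite{La}, Daemi and
Lidman \cite{DL}, and the account of the general case in \cite{Lee}. So are
null-homologous knots in L--spaces, by Gainullin \cite{Gai}, and knots in
rational homology spheres whose homology class is non-zero and isotropic, by
Lee \cite{Lee}. In a hyperbolic integral homology sphere which is not an
L--space, these results cover just one homotopy class.

Here we treat almost every homotopy class, in every closed orientable hyperbolic
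3--manifold. We show that if surgery on $K$ preserves even the fundamental group,
then the geodesic homotopic to $K$ consists of boundedly many arcs, each of which
is short or runs alongside another strand of the same geodesic. The number of
such geodesics is at most about the square root of the number of all closed
geodesics. For knots in the remaining classes, the conclusions of all four
conjectures hold, as do their versions for homotopy equivalence. Nothing is
assumed about the way $K$ is knotted, and one should recall that each class
contains infinitely many hyperbolic knots \cite{My}. The oriented conjecture
remains open for the classes we leave out.

The proof takes place in the quotient of $\pi_1(Y)$ by the surgery slope, onto
which the fundamental group of the surgered manifold also maps. We use the
geometric small cancellation theory of Delzant and Gromov \cite{DG}, in the form
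given by Coulon \cite{C1,C2}. Two other ideas are borrowed. Our cochains are
relatives of the counting functions of Brooks \cite{Br}, and the device of
choosing a parameter which is good for finitely many triangles at once comes from
Rips and Sela \cite{RS} and Delzant \cite{De}. The principle that a fixed system
of equations cannot detect a sufficiently generic relator is familiar from the
first-order theory of groups \cite{KS,CFH}. We prove directly the abelian version
that we need, and then combine it with duality in $X$.

\section{Cosmetic surgery in a hyperbolic manifold}

We first say what it means for a geodesic to run alongside itself. Let $G$ be a
group of isometries of a complete CAT$(-1)$ space $\HH$; the main example is
$\pi_1(Y)$ acting on $\HH^3$. By an {\it axis} we mean a geodesic line
$A\subset\HH$ whose stabilizer $E$ is infinite cyclic, generated by an element
$g$ which translates $A$ by a positive distance. An interval in $A$ is a {\it
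piece} if it has length at most $1$, or lies within distance $1$ of a translate
$hA\ne A$. The {\it piece number} $p(A)$ is the least number of pieces into which
an interval of the form $[x,gx]\subset A$ can be divided. A lower bound on $p(A)$
is a geometric form of the classical small cancellation condition $C(p)$.

In a closed hyperbolic manifold, each non-trivial free homotopy class determines
an axis up to translation, and so has a piece number. Its {\it length} is that of
its geodesic representative. By Margulis \cite{Ma}, the number of classes of
length at most $L$ in a closed hyperbolic 3--manifold is asymptotic to
$e^{2L}/2L$.

Call a free homotopy class in $Y$ {\it exceptional} if it contains a knot on which
some non-trivial surgery gives a manifold $Y'$ with $\pi_1(Y')\cong\pi_1(Y)$.

\begin{theorem}\label{main}
Let $Y$ be a closed orientable hyperbolic 3--manifold. There is a constant $C$,
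depending only on $Y$, such that
\begin{itemize}
\item[\rm(a)] every non-trivial exceptional class has piece number at most $C$;
\item[\rm(b)] for $L\ge2$, at most $L^Ce^L$ classes of length at most $L$ are
exceptional.
\end{itemize}
A knot in any other class has no cosmetic surgery, true or reflective, and every
homeomorphism from its exterior to the exterior of a knot in $Y$ extends to a
homeomorphism of $Y$.
\end{theorem}

This comes from a bound which is independent of the ambient manifold. Say that a
presentation is {\it triangular} if each relator has length at most three. Every
finitely presented group has a finite triangular presentation.

\begin{theorem}\label{bound}
There is a universal constant $C$ with the following property. Let $Y$ be a closed
orientable 3--manifold, and let $\pi_1(Y)$ map onto a group $G$ of isometries of a
complete {\rm CAT}$(-1)$ space. Let $K\subset Y$ be a knot of finite order in
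$H_1(Y)$, whose class maps to a non-trivial element of the stabilizer of an axis
$A$. If $Y'$ is obtained by a non-trivial surgery on $K$, and $\pi_1(Y')$ has a
triangular presentation with $t$ relators, then
\[
p(A)\le C(t+1)^C .
\]
\end{theorem}

Theorem \ref{bound} is proved in the next two sections.

\medskip
\pf[Proof of Theorem \ref{main}]
If $K$ has infinite order in $H_1(Y)$, then $\mu$ is the unique slope which is
rationally null-homologous in $X$, and every non-trivial surgery lowers the first
Betti number. So exceptional classes have finite order in homology. Applying
Theorem \ref{bound} to a fixed triangular presentation of $\pi_1(Y)$ gives (a).

A homeomorphism from $X$ to a knot exterior in $Y$ pulls the meridian back to a
slope $r$ with $X(r)$ homeomorphic to $Y$. If the class of $K$ is not exceptional
then $r=\mu$, and the homeomorphism extends.

Finally, a primitive class has $O(L)$ powers of length at most $L$, so (b) follows
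from (a) and the next lemma.\qed

\begin{lemma}\label{count}
Given $Y$ as in Theorem \ref{main} and a number $p$, there is a constant $C$ such
that, for $L\ge2$, at most $L^Ce^L$ primitive classes have length at most $L$ and
piece number at most $p$.
\end{lemma}

\pf
The point is that half of such a geodesic determines the rest. In this proof
``bounded'' means bounded in terms of $Y$ and $p$. Fix $o\in\HH^3$. By the closing
lemma for the geodesic flow, there is $\eta>0$, smaller than the systole of $Y$,
with the following property. If $h\in\pi_1(Y)$ is non-trivial, and carries the
unit tangent vector of an oriented geodesic at one point to within $\eta$ of its
unit tangent vector at another point $x$, then $x$ lies within distance $1$ of the
axis of $h$.

Let $g$ represent a class as in the statement, of length $\ell$. Parametrize its
axis $A$ by arc length so that $[0,\ell]$ is divided into at most $p$ pieces, and
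conjugate so that $A(0)$ is a bounded distance from $o$. Two geodesics which stay
within distance $1$ along a long interval are exponentially close away from its
ends. So after discarding a set $Z\subset[0,\ell]$ of bounded length we are left
with boundedly many intervals, on each of which there are an isometry $\sigma$ of
$\R$ and an element $h\notin\langle g\rangle$ such that the unit tangent vectors of
\[
s\mapsto A(s)\qquad\text{and}\qquad s\mapsto hA(\sigma(s))
\]
stay within $\eta/2$ of each other. Multiplying $h$ by powers of $g$, subdividing,
and enlarging $Z$ by a bounded amount, we may assume that $\sigma$ takes values in
$[0,\ell]$ and that the intervals are more than $\eta$ apart. Regard $\sigma$ as a
piecewise isometry $[0,\ell]\setminus Z\to[0,\ell]$. No branch is the identity,
since $\eta$ is less than the systole. Hence $\sigma$ has only finitely many fixed
points.

Call $s$ and $s'$ {\it related} if $s'=\sigma(s)$, or $s=\sigma(s')$, or
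$\sigma(s)=\sigma(s')$. Let $U$ be the set of points outside $Z$ which are related
to no smaller point. Then $\sigma$ is injective on $U$, and $U\cap\sigma(U)$ is
finite. So $U$ has length at most $\ell/2$.

Now cut $[0,\ell]$ at boundedly many points $0=s_0<\dots<s_k=\ell$ so that each
complementary interval $(a,b)$ is of one of two kinds. A {\it new} interval lies
in $U\cup Z$. On a {\it copied} interval there are an isometric embedding
$\phi\colon[a,b]\to[0,\ell]$, with $\phi(s)<s$ in the interior, and an element
$h\ne1$, such that the unit tangent vectors of $A(s)$ and $hA(\phi(s))$ stay within
$\eta$. (For a relation $\sigma(s)=\sigma(s')$ with $s\ne s'$, the element $h$ is
non-trivial because $|s-s'|>\eta$.) Record $k$, the kind of each interval, and the
integer parts of the numbers $s_i$, $\phi(a)$ and $\phi(b)$. The number of possible
records is at most a bounded power of $L$.

Fix a record. Choose $g_i\in\pi_1(Y)$ with $g_io$ a bounded distance from
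$A(s_i)$, and count the possibilities for $g_{i+1}$ given $g_i$. Put
$[a,b]=[s_i,s_{i+1}]$, and note that $g_i$ determines the segment $A([0,a])$ up to
bounded error. For a new interval there are $O(e^{2(b-a)})$ possibilities, by
volume growth. For a copied interval there are boundedly many possibilities for
$h$, since it moves $A(\phi(a))$ close to $A(a)$. If $\phi(b)\le a$, then $h$
determines $A(b)$ up to bounded error. Otherwise $\phi$ is a translation, so
$A(a)$ and $A(b)$ both lie within distance $1$ of the axis of $h$. As they are
$b-a$ apart, $A(b)$ lies in one of two balls of bounded radius. Thus a copied
interval allows boundedly many $g_{i+1}$.

The element $g_k$ determines $g$ up to boundedly many choices, and the new
intervals have total length at most $L/2+O(1)$. So each record accounts for
$O(e^L)$ classes.\qed

\medskip
\noindent{\bf Remark}\quad
A simple closed geodesic of length $\ell$ in an exceptional class has a piece of
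length at least $\ell/C$, so its tube radius is $O(e^{-\ell/2C})$. A geodesic which
is not determined by its complement must therefore come exponentially close to
crossing itself.

\section{Coning off the knot}

Assume the hypotheses of Theorem \ref{bound}, and write $p=p(A)$. In this section
and the next all constants are universal, and we assume throughout that $p$ is
larger than a suitable universal constant.

Base $\pi_1(X)$ on $\bd X$, and let $r$ be the surgery slope. Since $r\ne\mu$, it
represents a non-zero power of $K$ in $\pi_1(Y)$. Orient it so that its image in
$G$ is $g^m$ with $m>0$, where $E=\langle g\rangle$. Let $N$ be the normal closure
of $g^m$, and put $\Gamma=G/N$. Both $\mu$ and $r$ die in $\Gamma$, so $\Gamma$ is
a quotient of $\pi_1(Y')$ as well as of $\pi_1(Y)$.

We begin by making all the pieces short, in the spirit of Gruber and Sisto
\cite{GS}. Let $\cG$ be the graph whose vertices are the points of $\HH$, with an
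edge of length one between $x$ and $y$ if either $d(x,y)\le1$, or there are two
distinct translates of $A$ each of which passes within distance $1$ of both $x$
and $y$. The group $G$ acts on $\cG$.

We write $(x\cdot y)_c=\frac12\bigl(d(c,x)+d(c,y)-d(x,y)\bigr)$. A space is {\it
$\delta$--hyperbolic} if
$(x\cdot z)_c\ge\min\{(x\cdot y)_c,(y\cdot z)_c\}-\delta$ for all $c,x,y,z$. A
subset is {\it strongly quasiconvex} if it is $2\delta$--quasiconvex and its
intrinsic metric exceeds the ambient one by at most $8\delta$.

\begin{lemma}\label{graph}
There are universal constants $\delta$ and $C$, and an $E$--invariant subset
$V\subset\cG$ containing $A$, such that
\begin{itemize}
\item[\rm(a)] $\cG$ is $\delta$--hyperbolic and $V$ is strongly quasiconvex;
\item[\rm(b)] for $h\notin E$, the $20\delta$--neighbourhoods of $V$ and $hV$ meet
in a set of diameter at most $C$;
\item[\rm(c)] there is a $C$--Lipschitz function $\zeta\colon\cG\to\R$ with
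$\zeta(gx)=\zeta(x)+p$.
\end{itemize}
\end{lemma}

\pf
We use Bowditch's criterion \cite[Proposition 3.1]{Bo}. Suppose each pair of
vertices of a connected graph is joined by a connected subgraph, that these
subgraphs form uniformly thin triangles, and that those joining equal or adjacent
vertices have uniformly bounded diameter. Then the graph is hyperbolic and the
subgraphs are Hausdorff close to geodesics, with constants depending only on the
given ones.

Take the subgraphs spanned by the geodesic segments of $\HH$. Triangles are thin
in $\HH$, and the diameter condition holds because neighbourhoods of lines in
$\HH$ are convex. So $\cG$ is uniformly hyperbolic, and geodesics of $\cG$ with
ends on $A$ stay within a universal distance $k$ of $A$. Let $V$ be the closed
$k$--neighbourhood of $A$. It is uniformly quasiconvex, and its intrinsic metric
exceeds that of $\cG$ by at most $4k$. Enlarging $\delta$ gives (a).

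Let $\Pi\colon\HH\to A$ be nearest point projection. In a CAT$(-1)$ space, a
geodesic from $x$ to $y$ passes within distance $1$ of each point of
$[\Pi x,\Pi y]$ which is more than a universal distance from the ends. Hence, if
$x$ and $y$ lie within distance $1$ of a translate $hA\ne A$, then $[\Pi x,\Pi y]$
is a union of at most $C_0$ pieces, with $C_0$ universal. Pieces have diameter at
most one in $\cG$. It follows that $\Pi$ is a $C_0$--Lipschitz retraction of the
vertices of $\cG$ onto $A$, and that $\Pi(hA)$ has diameter at most $C_0$ in
$\cG$. A vertex within distance $k'$ of both $A$ and $hA$ in $\cG$ is therefore
within $k'+2C_0k'$ of $\Pi(hA)$. This gives (b).

Divide an interval $[x,gx]\subset A$ into $p$ pieces, and extend the division
periodically. By minimality no piece contains three division points. Let
$\xi\colon A\to\R$ be the piecewise linear function taking the value $i$ at the
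$i$th division point. It varies by at most $3$ on any piece. So $\zeta=\xi\circ\Pi$,
extended linearly over edges, satisfies (c).\qed

\medskip
The {\it cone} of radius $\rho$ on $V$ is $V\times[0,\rho]$ with $V\times\{0\}$
collapsed to an {\it apex}. The distance between $(y,u)$ and $(y',u')$ is the
distance in $\HH^2$ between points at radii $u$ and $u'$ which subtend an angle
$\min\{\pi,\,d_V(y,y')/\sinh\rho\}$, where $d_V$ is the intrinsic metric. We need
the following result; see \cite{DG}, \cite[Proposition 6.7]{C1} and \cite{C2}.

\medskip
\noindent{\bf Small cancellation theorem}\quad{\it
There are positive constants $\delta_0,\delta_1,\Delta_0,\rho_0$ with the following
property. Let $G$ act isometrically on a $\delta$--hyperbolic geodesic space, with
$\delta\le\delta_0$, and let $\rho\ge\rho_0$. Take a $G$--orbit of pairs $(H,V)$,
where $V$ is strongly quasiconvex and $H$ is a subgroup preserving $V$. Suppose that
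the $20\delta$--neighbourhoods of the sets in distinct pairs meet in diameter at most
$\Delta_0$, and that non-trivial elements of $H$ move every point at least
$2\pi\sinh\rho$. Attach a cone of radius $\rho$ along each of the sets, and divide by
the group generated by the subgroups $H$. The result is a $\delta_1$--hyperbolic
length space.}

\medskip
Shrink the metric on $\cG$ by a universal factor so that Lemma \ref{graph} gives the
bounds $\delta_0$ and $\Delta_0$. The function $\zeta$ is now $C_1$--Lipschitz, with
$C_1$ universal. Define $\rho$ by
\begin{equation}\label{rho}
2\pi\sinh\rho=p/C_1 .
\end{equation}
By Lemma \ref{graph}(c), the theorem applies to the orbit of
$(\langle g^m\rangle,V)$. We obtain a $\delta_1$--hyperbolic length space $\Omega$
on which $\Gamma$ acts. A point of $\cG$ and its image in $\Omega$ will be denoted by
the same letter.

Let $\cC\subset\Omega$ be the set of apexes, and $c_0$ the apex of the cone on $V$.
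Then $\cC=\Gamma/S$, where $S$ is the image of $E$, a {\it finite} cyclic group.
Distinct apexes are at least $2\rho$ apart, and a point outside the open cone with
apex $c$ is at least $\rho$ from $c$.

Send the point $(y,u)$ of the cone on $V$ to the point of $\HH^2$ with polar
coordinates $(u,\,2\pi\zeta(y)/p)$. This map is $E$--invariant, and by \eqref{rho} it
does not increase distances. A path which leaves the cone cannot be a short cut
between points of radius at most $\rho/3$. So we get an $S$--invariant
$1$--Lipschitz map $f$ from the closed $\rho/3$--ball about $c_0$ in $\Omega$ to
$\HH^2$, preserving distance to the centre. The next lemma spreads its angular
coordinate over the rest of $\Omega$. Distance in $\R/\Z$ is written
$|\alpha-\alpha'|$.

\begin{lemma}\label{angle}
There are universal constants $a,C_2>0$ and, for each $c\in\cC$, a function
$\theta_c$ from $\{x\in\Omega: d(c,x)\ge\rho/3\}$ to $\R/\Z$, such that
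$\theta_{\gamma c}(\gamma x)=\theta_c(x)$ for $\gamma\in\Gamma$, and
\begin{equation}\label{decay}
|\theta_c(x)-\theta_c(y)|\le C_2\,e^{-a(x\cdot y)_c}.
\end{equation}
Moreover $|\theta_{c_0}(y)-\zeta(y)/p|<1/10$ for $y\in A$.
\end{lemma}

\pf
It is enough to construct an $S$--invariant $\theta_{c_0}$. All Gromov products in
this proof are based at $c_0$. A {\it shadow} of $x$ is a point $x^*$ at distance
$\rho/3$ from $c_0$ with $(x\cdot x^*)\ge\rho/3-1$; one is found on any nearly
shortest path from $c_0$ to $x$. Let $w(x)$ be the direction of $f(x^*)$, regarded as
a unit complex number. By choosing a shadow for one point of each $S$--orbit we make
$w$ invariant under $S$.

Two points of $\HH^2$ at radius $u$ which subtend an angle $\omega$ are at a distance
$d$ with $\sin(\omega/2)=\sinh(d/2)/\sinh u\le e^{d/2-u}$. Also
$(x^*\cdot y^*)\ge\min\{(x\cdot y),\rho/3-1\}-2\delta_1$. Whichever shadows are used,
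it follows that
\begin{equation}\label{rough}
|w(x)-w(y)|\le 2e^{-(x^*\cdot y^*)}\le Ce^{-(x\cdot y)}+\eta,
\qquad\text{where }\eta=Ce^{-\rho/3}.
\end{equation}
It remains to remove the additive error.

Choose $a\in(0,1]$ with $e^{a\delta_1}\le\sqrt2$, and put $q(x,y)=e^{-a(x\cdot y)}$.
Then $q(x,z)\le\sqrt2\max\{q(x,y),q(y,z)\}$. Frink's argument \cite{Fr} gives
$q(x_0,x_k)\le2\sum q(x_{i-1},x_i)$: split the sequence at the step where the partial
sums pass half the total, and apply induction to the two sides. So the infimum of
these sums over sequences from $x$ to $y$ is a pseudometric $D$, with
$q/2\le D\le q$ for $x\ne y$.

Define $v=v_1+iv_2$ by
\[
v_1(x)=\inf_y\{\operatorname{Re}w(y)+2CD(x,y)\},\qquad
v_2(x)=\inf_y\{\operatorname{Im}w(y)+2CD(x,y)\}.
\]
Both functions are $S$--invariant and $2C$--Lipschitz for $D$, and \eqref{rough}
gives $|v-w|\le2\eta$. As $\eta$ is small, $\theta_{c_0}=(\arg v)/2\pi$ is defined,
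and it satisfies \eqref{decay} because $D\le q$. For $y\in A$, the point $(y,\rho/3)$
of the cone is a shadow of $y$, with direction $e^{2\pi i\zeta(y)/p}$. Comparing it
with the chosen shadow by \eqref{rough} gives the last assertion.\qed

\section{A well chosen angle}

We now fix an angle $s\in\R/\Z$ and count how often the functions $\theta_c$ pass
through it. Doing this in two ways will give a cocycle for $Y$ and, when $s$ is well
chosen, a cocycle for $Y'$. Here a {\it cocycle} is a map $n$ from a group to a
module with $n(hh')=n(h)+h\,n(h')$. Our module is $\Z^\cC$, the group of all integer
valued functions on $\cC$.

For $\alpha,\alpha'\in\R/\Z$ with $|\alpha-\alpha'|<1/2$, define a function
$j(\alpha,\alpha')$ on $\R/\Z$ as follows. If the short arc from $\alpha$ to $\alpha'$
runs in the positive direction, it is the indicator function of $[\alpha,\alpha')$;
otherwise it is $-j(\alpha',\alpha)$. If three angles are pairwise less than $1/3$
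apart, then
\begin{equation}\label{add}
j(\alpha,\alpha')+j(\alpha',\alpha'')+j(\alpha'',\alpha)=0 .
\end{equation}
Put
\[
\eps=C_2\,e^{-a\rho/2}.
\]
Let $j_\eps(\alpha,\alpha')$ agree with $j(\alpha,\alpha')$ at points within $\eps$
of both $\alpha$ and $\alpha'$, and vanish elsewhere. It equals $j(\alpha,\alpha')$
when $|\alpha-\alpha'|\le\eps$, and we take it to be zero whenever
$|\alpha-\alpha'|>2\eps$. It is antisymmetric, and has $L^1$ norm at most $\eps$. As
one of its arguments moves, at most one end of its support moves, and at the same
speed. So $j_\eps$ is $1$--Lipschitz in each argument as a map to $L^1(\R/\Z)$.

Fix $o\in A$. For $x,y$ in the orbit $\Gamma o\subset\Omega$, define
$b(x,y)\in\Z^\cC$ by
\[
b_c(x,y)=j_\eps\bigl(\theta_c(x),\theta_c(y)\bigr)(s).
\]
Then $b$ is antisymmetric and $\Gamma$--equivariant.

Say that an apex $c$ is {\it near} the pair $x,y$ if $(x\cdot y)_c<\rho/2$. If it is
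not, then $|\theta_c(x)-\theta_c(y)|\le\eps$ by \eqref{decay}. If $c\ne c'$ are both
near, then $d(y,c)\le d(x,y)-d(x,c)+\rho$, and likewise for $c'$. Hyperbolicity gives
\[
d(c,c')+d(x,y)\le\max\{d(x,c)+d(y,c'),\ d(x,c')+d(y,c)\}+2\delta_1 ,
\]
and since $d(c,c')\ge2\rho$ we conclude that
\begin{equation}\label{spaced}
|d(x,c)-d(x,c')|\ge\rho-2\delta_1\ge\rho/2 .
\end{equation}
In particular, only finitely many apexes are near a given pair.

\begin{lemma}\label{cocycle}
For each $s$ there is a cocycle $n\colon G\to\Z^\cC$ such that $n(g^m)$ is $m$ times
the indicator function of $c_0$, and $n(h)-b(o,ho)$ has finite support for each
$h\in G$.
\end{lemma}

\pf
Fix a large universal constant $\kappa\ge2$. A {\it chain} in $\Omega$ is a sequence
$x_0,\dots,x_k$ with consecutive points at most $\kappa$ apart, and a {\it small
triangle} is a triple of diameter at most $\kappa$. The Rips complex of a hyperbolic
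space is simply connected, so every closed chain is the boundary of a finite sum of
small triangles. For a chain staying at least $\rho/3$ from $c$, define its {\it
crossing number} about $c$ to be
\[
\sum_{i=1}^k j\bigl(\theta_c(x_{i-1}),\theta_c(x_i)\bigr)(s).
\]
Consecutive angles are close by \eqref{decay}. By \eqref{add}, the crossing number
vanishes on the boundary of any small triangle which stays at least $\rho/3$ from
$c$.

Given $h\in G$, join $o$ to $ho$ in $\HH$ by steps of length at most one. The image
in $\Omega$ is a chain staying at least $\rho$ from every apex. Let $n_c(h)$ be its
crossing number about $c$. Since $\HH$ is simply connected, two such chains differ by
boundaries of small triangles coming from $\HH$. So $n$ is well defined, and
concatenating chains shows that it is a cocycle.

For $h=g^m$ we may travel along $A$. The resulting chain is closed in $\Omega$, and
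by the last part of Lemma \ref{angle} the function $\theta_{c_0}$ winds $m$ times
along it. The chain bounds a sum of small triangles in the cone with apex $c_0$, so
its other crossing numbers vanish. This gives the value of $n(g^m)$.

For general $h$, put $x=o$ and $y=ho$, and take a second chain from $x$ to $y$ along a
path in $\Omega$ of length at most $d(x,y)+1$. The two chains differ by the boundaries
of finitely many small triangles, which come within $\rho/3$ of only finitely many
apexes. So the second chain computes $n_c(h)$ for all but finitely many $c$. Discard
also the finitely many $c$ near $x,y$. For the remaining $c$, each point $z$ of the
second chain has
\[
d(c,z)\ge(x\cdot z)_c\ge(x\cdot y)_c-1\ge\rho/2-1 .
\]
So all the angles $\theta_c(z)$ lie in a short arc. By \eqref{add} the crossing number
is then $j(\theta_c(x),\theta_c(y))(s)$, which equals $b_c(x,y)$.\qed

\medskip
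The function $b$ need not satisfy the cocycle identity. However, on any one triangle,
no matter how large, it does so for most $s$.

\begin{lemma}\label{triangle}
For $x,y,z\in\Gamma o$, the set of $s\in\R/\Z$ for which
$b(x,y)+b(y,z)+b(z,x)\ne0$ has measure at most $84\eps$.
\end{lemma}

\pf
Let $F_c=b_c(x,y)+b_c(y,z)+b_c(z,x)$, regarded as a function of $s$. It is integer
valued, so it suffices to prove that $\sum_c\|F_c\|_1\le84\eps$. The properties of
$j_\eps$ give
\begin{equation}\label{two}
\|F_c\|_1\le3\eps\qquad\text{and}\qquad
\|F_c\|_1\le2\,|\theta_c(y)-\theta_c(z)| ,
\end{equation}
and the second estimate holds equally for the other two sides.

If $c$ is near none of the three sides, then $j_\eps=j$ on each, and $F_c=0$ by
\eqref{add}. Consider the apexes near the side $x,y$, and put
$t_c=d(x,c)-(y\cdot z)_x$. This measures the position of $c$ along the side, starting
from the centre of the triangle. By \eqref{spaced} the numbers $t_c$ are at least
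$\rho/2$ apart. So at most nine have $|t_c|\le2\rho$, and these contribute at most
$27\eps$.

From each of the others, two vertices of the triangle are seen in nearly the same
direction. Indeed,
\[
(y\cdot z)_c\ge(y\cdot z)_x-d(x,c)=-t_c,\qquad
(x\cdot z)_c\ge(x\cdot z)_y-d(y,c)\ge t_c-\rho .
\]
By \eqref{decay} and \eqref{two}, $\|F_c\|_1\le2C_2e^{-a(|t_c|-\rho)}$. These apexes
therefore contribute at most
\[
4C_2\sum_{k\ge0}e^{-a(\rho+k\rho/2)},
\]
which is less than $\eps$ since $\rho$ is large. Each side thus accounts for at most
$28\eps$.\qed

\medskip
\pf[Proof of Theorem \ref{bound}]
By \eqref{rho}, $\eps$ is at most a universal multiple of $p^{-a/2}$. So it is enough
to show that $84\eps t\ge1$. Suppose not.

The group $\pi_1(Y')$ acts on $\Omega$ through $\Gamma$. Each relator $uvw$ of the
given presentation determines a triangle $o,\ uo,\ uvo$; for shorter relators we allow
trivial letters. By Lemma \ref{triangle}, we can choose $s$ so that $b$ sums to zero
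around all $t$ of these triangles. Let $B$ be the cocycle on the free group on the
generators with $B(u)=b(o,uo)$ for each generator $u$. The same formula holds for
inverses of generators, because $b$ is antisymmetric and equivariant. On a relator,
\[
B(uvw)=b(o,uo)+b(uo,uvo)+b(uvo,o)=0 .
\]
Hence $B$ descends to a cocycle $\pi_1(Y')\to\Z^\cC$.

Pull back both $B$ and the cocycle $n$ of Lemma \ref{cocycle} to $\pi_1(X)$, and put
$\psi=n-B$. As $n$ comes from $Y$ and $B$ comes from $Y'$,
\begin{equation}\label{values}
n(\mu)=0,\qquad \psi(r)=n(r)=m\,\mathbf 1_{c_0}.
\end{equation}
Now $\pi_1(X)$ is generated by the conjugates of $r$ together with lifts of the
generators of $\pi_1(Y')$. On the former, $\psi(hrh^{-1})=h\,\psi(r)$ has finite
support. On the latter, $\psi$ has finite support by Lemma \ref{cocycle}. By the
cocycle identity, {\it every value of $\psi$ has finite support}.

Regard functions on $\cC=\Gamma/S$ as functions on $\Gamma$. Since $S$ is finite, the
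values of $\psi$ still have finite support. Summing over $\Gamma$ therefore turns
$\psi$ into a homomorphism
\[
\chi\colon\pi_1(X)\to\Z,\qquad\text{with}\quad\chi(r)=m|S|\ne0 .
\]
We claim that $\chi(\mu)=0$.

For $\gamma\in\Gamma$, translating the values of $n$ on the right by $\gamma$ gives
another cocycle $n^\gamma\colon\pi_1(X)\to\Z^\Gamma$. By \eqref{values},
$n^\gamma(\mu)=0$ and $n^\gamma(r)=m\,\mathbf 1_{S\gamma}$. There is an invariant
pairing $\langle\ ,\ \rangle$ between finitely supported functions and arbitrary
functions on $\Gamma$, given by summing their product. With it we form the cup product
of $\psi$ and $n^\gamma$, a class in $H^2(X;\Z)$. The commuting elements $\mu$ and $r$
span a torus whose class is a multiple of $[\bd X]$, and this is zero in $H_2(X)$. As
$\mu$ and $r$ act trivially on the coefficients, evaluating the cup product on this
torus gives
\[
0=\langle\psi(\mu),n^\gamma(r)\rangle-\langle\psi(r),n^\gamma(\mu)\rangle
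 =m\,\langle\psi(\mu),\mathbf 1_{S\gamma}\rangle .
\]
So $\psi(\mu)$ sums to zero over each coset $S\gamma$, which proves the claim.

Thus $\chi$ descends to $\pi_1(Y)$. It is non-zero on $r$, which is a power of $K$.
This is impossible, since $K$ has finite order in $H_1(Y)$.\qed

\section{Concluding Remarks}

Theorem \ref{bound} does not require $Y$ to be hyperbolic. In other manifolds it is
convenient to sample homotopy classes by a random walk.

\begin{theorem}\label{random}
Let $Y$ be a closed orientable 3--manifold whose fundamental group is not virtually
solvable, and let $w_k$ be the simple random walk on $\pi_1(Y)$ for a finite symmetric
generating set. The probability that the class of $w_k$ is exceptional tends to zero
as $k\to\infty$.
\end{theorem}

\pf
By geometrization, one of the following holds. The manifold is hyperbolic, and
$\pi_1(Y)$ acts on $\HH^3$. It is Seifert fibred over a hyperbolic orbifold, and
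$\pi_1(Y)$ acts on $\HH^2$ through the orbifold group. It is irreducible and not
geometric, and $\pi_1(Y)$ acts on the tree of the torus decomposition, acylindrically
by \cite{WZ}. Or it is a non-trivial connected sum, and $\pi_1(Y)$ acts on a tree with
trivial edge stabilizers. In each case the image $G$ is a non-elementary group acting
acylindrically on a complete CAT$(-1)$ space, with no non-trivial finite normal
subgroup.

For such groups we use the small cancellation estimates of Maher and Sisto \cite{MS}
and Maher and Tiozzo \cite{MT}. There is $\lambda>0$ such that, for each $\beta>0$,
the following holds with probability tending to one: the image of $w_k$ translates a
line by at least $\lambda k$ and generates its stabilizer, and this line fellow travels
each of its other translates for a distance at most $\beta k$. Its piece number is
then at least $\lambda/\beta$, once $\beta k\ge1$. On the other hand, as in the proof
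of Theorem \ref{main}, Theorem \ref{bound} bounds the piece number of the axis of an
exceptional class in terms of $Y$ alone. Now take $\beta$ small.\qed

\medskip
\noindent{\bf Remarks}\quad
(1) Some non-trivial classes must be excluded in Theorem \ref{main}. Ren's construction
\cite{Ren}, applied with long slopes, gives closed hyperbolic manifolds containing
geodesics with reflective cosmetic surgeries.

(2) The argument never compares $Y'$ with $Y$, except through their Betti numbers. So
the bounds of Theorem \ref{main} hold equally for the classes containing a knot with a
non-trivial surgery to any fixed manifold $Y'$ with $b_1(Y')\ge b_1(Y)$, the constant
now depending on $Y'$ too.

(3) The method needs the quotient $\Gamma$ to be large. It says nothing, for instance,
about integral surgery on a knot which normally generates $\pi_1(Y)$. A proof of the
full oriented conjecture will have to treat such knots by other means.

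\medskip
The exponent in Theorem \ref{main}(b) comes from classes like $x\,u\,x^{-1}v$, in which
an arbitrary long word $x$ occurs twice. We know no reason why so many of these should
really be exceptional.

\medskip
\noindent{\bf Question}\quad
In a closed hyperbolic 3--manifold, is the number of exceptional classes of length at
most $L$ bounded by a polynomial in $L$?

\end{document}
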